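\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{questions}[theorem]{Questions}

\title{Weak expectations for maximal completions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper concerns the problem of whether Lance's weak expectation property (WEP) for a maximal $C^*$-completion forces amenability. For the free group, this is Kirchberg's form of the Connes embedding problem.

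We solve the problem in coarse geometry: a bounded geometry metric space has property A if and only if its maximal uniform Roe algebra has the WEP, if and only if that algebra is a quotient of one with the WEP. We also characterise amenable actions in this way. For groups our answer is partial. It covers wreath products and several of the standard families of non-amenable groups without free subgroups.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Lance}, Lance introduced the \emph{weak expectation property} (WEP), and showed that the reduced $C^*$-algebra of a discrete group $G$ has it exactly when $G$ is amenable. The corresponding problem for the full $C^*$-algebra $C^*(G)$ is much deeper. Kirchberg \cite{Kir} proved that for free groups it is equivalent to the Connes embedding problem, so even this case was only decided by the theorem $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}. Call a $C^*$-algebra \emph{QWEP} if it is a quotient of one with the WEP. It is now known that $C^*(G)$ is not QWEP if $G$ has a non-abelian free subgroup, or if $G$ has a non-hyperlinear quotient (see \cite{ALT} for such groups). As far as we know, it is open whether the WEP for $C^*(G)$ implies that $G$ is amenable.

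The same problem arises for any maximal completion. We will be mainly interested in the \emph{maximal uniform Roe algebra} $C^*_{u,max}(X)$ of a metric space $X$ of bounded geometry, where the role of amenability is played by Yu's property A. Two families of results are close to this problem. Sako \cite{Sako} showed that property A is equivalent to exactness, and to local reflexivity, of the reduced algebra $C^*_u(X)$. Very recently Deng and Tian \cite{DT}, and Fu, Li and Zhang \cite{FLZ}, showed that it is equivalent to the equality $C^*_{u,max}(X)=C^*_u(X)$. These results do not address the WEP, which holds for many non-exact algebras.

We prove the following. All crossed products in this paper are maximal.

\begin{theorem}\label{main}
\begin{enumerate}
\item A bounded geometry metric space $X$ has property A if and only if $C^*_{u,max}(X)$ has the WEP, if and only if $C^*_{u,max}(X)$ is QWEP (Theorem \ref{roethm}).
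\item For two such spaces, $C^*_{u,max}(X)\odot C^*_{u,max}(Y)$ has a unique $C^*$-norm if and only if $X$ or $Y$ has property A (Theorem \ref{roethm}).
\item An action of a countable group $G$ on a compact metrizable space $\Omega$ is amenable if and only if $C(\Omega\times\T^G)\rtimes G$ is QWEP (Theorem \ref{actthm}).
\item For a non-trivial countable amenable group $L$, a countable group $G$ is amenable if and only if $C^*(L\wr G)$ is QWEP (Theorem \ref{wreath}).
\item The full $C^*$-algebra is not QWEP for any of the following: the free Burnside groups $B(m,kn)$ with $m\geq 3$, $k\geq 2$ and $n\geq 665$ odd; finitely generated residually finite groups of positive rank gradient; Monod's non-amenable groups of piecewise projective homeomorphisms (Theorem \ref{groups}).
\end{enumerate}
\end{theorem}

Parts (1) and (2) settle the coarse geometric problem completely. In particular, a countable group $G$ is exact if and only if $\ell^\infty(G)\rtimes G$ is QWEP. We do \emph{not} settle the problem for arbitrary groups: parts (4) and (5) are what we can prove there. Their interest is that they apply to groups with no free subgroups.

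Every proof consists of factoring the identity map of the full $C^*$-algebra of a free group approximately through the algebra in question. The closest earlier construction we know is due to Willett and Yu \cite[Lemma 7.4]{WY}. They use an invariant mean to produce a completely positive left inverse to the map from $C^*(G)$ to the maximal uniform Roe algebra of a box space of $G$. Our map in Section \ref{roesec} is a version of theirs, in which the group acts on only a sparse part of the space and is unrelated to its metric. Replacing free subgroups by free subrelations is a familiar use of the theorem of Gaboriau and Lyons \cite{GL}; compare the work of Monod and Ozawa \cite{MO} on Dixmier's problem. We use $\mathrm{MIP}^*=\mathrm{RE}$ only through Theorem \ref{input} below. Some such input is unavoidable, as part (5) applied to a free group recovers the failure of Connes embedding.

\subsection*{Outline}
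Section \ref{domsec} isolates the factorisation property we need, which we call domination, and shows that it rules out QWEP. Section \ref{cpsec} builds completely positive maps from cocycles. Section \ref{roesec} treats Roe algebras, Section \ref{actsec} treats actions, and Section \ref{gpsec} treats groups. Section \ref{qsec} lists some problems that remain.

\section{Domination and tensor norms}\label{domsec}

In this section we define domination and derive its consequences for tensor products. Throughout the paper, $\F$ is the free group on two generators $a,b$, and `ucp' means unital and completely positive. We refer to \cite{BO,Oz} for background on the WEP. Nuclear $C^*$-algebras have the WEP, and the WEP passes to unitisations.

We will use the following known results. The first is from \cite{Kir}. The second is the combination of \cite{Kir} and \cite{MIP}. See also \cite[Chapter 13]{BO}.

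\begin{theorem}\label{input}
\begin{enumerate}
\item If $W$ has the WEP, then the minimal and maximal norms agree on $W\odot C^*(\F)$.
\item The minimal and maximal norms do not agree on $C^*(\F)\odot C^*(\F)$.
\end{enumerate}
\end{theorem}

\begin{definition}\label{domdef}
A unital $C^*$-algebra $A$ \emph{dominates} $\F$ if for every $\epsilon>0$ there are $k\in\N$, a ucp map $\Phi:M_k(A)\to C^*(\F)$, and contractions $v_a,v_b\in M_k(A)$ such that $\|\Phi(v_s)-s\|<\epsilon$ for $s\in\{a,b\}$.
\end{definition}

\begin{lemma}\label{perm}
If a quotient of $A$ dominates $\F$, then so does $A$. If $H$ is a subgroup or a quotient of a group $G$ and $C^*(H)$ dominates $\F$, then so does $C^*(G)$.
\end{lemma}

\begin{proof}
Contractions lift to contractions under quotient maps, which deals with quotients. For a subgroup, compose $\Phi$ with the conditional expectation $M_k(C^*(G))\to M_k(C^*(H))$.
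\end{proof}

\begin{lemma}\label{factor}
If $A$ dominates $\F$, then there are ucp maps
$$
C^*(\F)\xrightarrow{\ \theta_n\ }M_{k_n}(A)\xrightarrow{\ \Phi_n\ }C^*(\F)
$$
such that $\Phi_n\circ\theta_n$ converges pointwise in norm to the identity.
\end{lemma}

\begin{proof}
Take $k_n$, $\Phi_n$ and $v_s=v_{n,s}$ as in Definition \ref{domdef} for $\epsilon=1/n$. The unitaries
$$
\begin{pmatrix} v_s & (1-v_sv_s^*)^{1/2}\\ (1-v_s^*v_s)^{1/2} & -v_s^*\end{pmatrix},\qquad s\in\{a,b\},
$$
define a $*$-homomorphism $C^*(\F)\to M_2(M_{k_n}(A))$. Let $\theta_n$ be its top left corner, so that $\theta_n(s)=v_{n,s}$.

The maps $\Phi_n\circ\theta_n$ together give a ucp map
$$
\psi:C^*(\F)\to \ell^\infty(\N,C^*(\F))/c_0(\N,C^*(\F))
$$
which agrees with the constant embedding on $a$ and $b$. As $\psi(a)$ and $\psi(b)$ are unitary, $a$ and $b$ lie in the multiplicative domain of $\psi$. Hence $\psi$ is a $*$-homomorphism, and it equals the constant embedding.
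\end{proof}

\begin{proposition}\label{obstruct}
If $A$ and $B$ dominate $\F$, then the minimal and maximal norms on $A\odot B$ are different. If $A$ dominates $\F$, then $A$ is not QWEP.
\end{proposition}

\begin{proof}
Let $\theta_n,\Phi_n$ and $\eta_n,\Psi_n$ be given by Lemma \ref{factor} for $A$ and $B$ respectively. Suppose the two norms agree on $A\odot B$, and so on each $M_k(A)\odot M_l(B)$. Tensor products of ucp maps are contractive for both norms. Thus for $x\in C^*(\F)\odot C^*(\F)$ we have
\begin{align*}
\|x\|_{max}&=\lim_n\|(\Phi_n\theta_n\otimes\Psi_n\eta_n)(x)\|_{max}
\leq\liminf_n\|(\theta_n\otimes\eta_n)(x)\|_{max}\\
&=\liminf_n\|(\theta_n\otimes\eta_n)(x)\|_{min}\leq\|x\|_{min}.
\end{align*}
This contradicts part (2) of Theorem \ref{input}.

Now suppose that $A$ is a quotient of an algebra $W$ with the WEP. We may take $W$ to be unital. Then $W$ dominates $\F$ by Lemma \ref{perm}, and $C^*(\F)$ clearly dominates $\F$. The first statement now contradicts part (1) of Theorem \ref{input}.
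\end{proof}

\section{Completely positive maps from cocycles}\label{cpsec}

In this section we give three elementary lemmas, and use them to construct ucp maps from crossed products to $C^*(\F)$. A \emph{cocycle} on an equivalence relation is a map $\sigma$ from the set of equivalent pairs to $\F$ such that $\sigma(y'',y')\sigma(y',y)=\sigma(y'',y)$.

\begin{lemma}\label{extend}
Let $\mathcal{A}$ be a unital $*$-algebra spanned by its unitaries, and let $A$ be its maximal $C^*$-completion. Let $\Phi:\mathcal{A}\to C^*(\F)$ be a unital linear map such that the matrix $[\Phi(T_i^*T_j)]_{i,j}$ is positive for all $T_1,\dots,T_m\in\mathcal{A}$. Then $\Phi$ extends to a ucp map on $A$.
\end{lemma}

\begin{proof}
This is Stinespring's construction. Represent $C^*(\F)$ faithfully on a Hilbert space $K$. The form $\langle S\otimes\xi,T\otimes\eta\rangle=\langle\xi,\Phi(S^*T)\eta\rangle$ on $\mathcal{A}\odot K$ is positive semi-definite. Left multiplication by a unitary preserves it, so left multiplication defines a bounded $*$-representation $\pi$ of $\mathcal{A}$ on the separated completion. We have $\Phi(T)=V^*\pi(T)V$, where $V\xi=1\otimes\xi$, and $\pi$ extends to $A$.
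\end{proof}

\begin{lemma}\label{square}
Let $\sigma$ be a cocycle on an equivalence relation $\sim$ on a finite set $E$. Let $c_y\in M_{1\times m}(\C)$ be a row vector for each $y\in E$. Then
$$
\sum_{y'\sim y}c_{y'}^*c_y\otimes\sigma(y',y)
$$
is a positive element of $M_m(C^*(\F))$.
\end{lemma}

\begin{proof}
Choose $y_0$ in an equivalence class. The terms coming from this class add up to $r^*r$, where $r=\sum_{y\sim y_0}c_y\otimes\sigma(y_0,y)$.
\end{proof}

\begin{lemma}\label{coeff}
Let $x=\sum_{w\in\F}x_ww$ be a contraction in $C^*(\F)$ with summable, non-negative coefficients. Then $\|x-s\|\leq 2(1-x_s)$ for every $s\in\F$.
\end{lemma}

\begin{proof}
Applying the trivial representation gives $\sum_wx_w\leq1$. Now use the triangle inequality.
\end{proof}

Let now $G$ be a countable group acting on a compact metrizable space $\Omega$, and let $\mu$ be a $\sigma$-finite quasi-invariant Borel measure on $\Omega$. Write $D$ for the Radon--Nikodym cocycle of the orbit relation. It is characterised by the formula
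\begin{equation}\label{transport}
\int\sum_{z\in Gy}H(z,y)\,d\mu(y)=\int\sum_{y\in Gz}H(z,y)D(y,z)\,d\mu(z)
\end{equation}
for non-negative Borel functions $H$. Write $u_g$ for the canonical unitaries in $C(\Omega)\rtimes G$.

\begin{proposition}\label{cpmap}
Let $I\subseteq\Omega$ be a Borel set with $\mu(I)=1$. Let $S$ be a Borel equivalence relation on $I$ contained in the orbit relation of $G$, and let $\sigma:S\to\F$ be a Borel cocycle. Then there is a ucp map $\Phi:C(\Omega)\rtimes G\to C^*(\F)$ such that
$$
\Phi(u_gf)=\int_{\{y\in I\,:\,(gy,y)\in S\}}f(y)\,D(gy,y)^{1/2}\,\sigma(gy,y)\,d\mu(y)
$$
for all $g\in G$ and $f\in C(\Omega)$.
\end{proposition}

\begin{proof}
The integral converges in $\ell^1(\F)$ by the Cauchy--Schwarz inequality. So the formula defines a unital linear map on the algebraic crossed product.

For a finite sum $T=\sum_gu_gf_g$, let $T(y',y)=\sum_{g:gy=y'}f_g(y)$. These are the matrix coefficients of $T$ in the natural $*$-representation on $\ell^2(Gy)$, and
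$$
\Phi(T)=\int_I\sum_{y':(y',y)\in S}T(y',y)D(y',y)^{1/2}\sigma(y',y)\,d\mu(y).
$$
Given $T_1,\dots,T_m$, define row vectors
$$
c_{z,y}=D(y,z)^{1/2}\big(T_1(z,y),\dots,T_m(z,y)\big).
$$
For each $z$, only finitely many of them are non-zero. We have
$$
(T_i^*T_j)(y',y)=\sum_z\overline{T_i(z,y')}\,T_j(z,y)
$$
and $D(y',y)^{1/2}D(y,z)=D(y',z)^{1/2}D(y,z)^{1/2}$. Applying line \eqref{transport} therefore gives
$$
[\Phi(T_i^*T_j)]_{i,j}=\int_\Omega\ \sum_{(y',y)\in S\cap(Gz\times Gz)}c_{z,y'}^*c_{z,y}\otimes\sigma(y',y)\,d\mu(z),
$$
where all sums and integrals converge absolutely. The integrand is positive by Lemma \ref{square}, so Lemma \ref{extend} applies.
\end{proof}

\begin{corollary}\label{subrel}
Assume that $\mu$ is invariant. Let $I$ be a Borel set of finite positive measure, with an essentially free Borel action of $\F$ whose orbits are contained in $G$-orbits. Then $C(\Omega)\rtimes G$ dominates $\F$, and one can take $k=1$ in Definition \ref{domdef}.
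\end{corollary}

\begin{proof}
Normalise so that $\mu(I)=1$, and discard a null set so that $\F$ acts freely. Let $S$ be the orbit relation of $\F$, let $\sigma(wy,y)=w$, and let $\Phi$ be given by Proposition \ref{cpmap}. Here $D=1$.

Fix $s\in\{a,b\}$ and $\epsilon>0$. Partition $I$ into Borel sets $E_g$, for $g\in G$, such that $sy=gy$ on $E_g$. The sets $gE_g=sE_g$ are also disjoint. Choose finitely many compact sets $K_g\subseteq E_g$ with $\sum_g\mu(K_g)>1-\epsilon$. Choose open sets $U_g\supseteq K_g$ such that the $U_g$ are disjoint and the $gU_g$ are disjoint. Choose continuous functions $f_g:\Omega\to[0,1]$ supported in $U_g$ and equal to $1$ on $K_g$.

Set $v_s=\sum_gu_gf_g$. Then $v_s^*v_s=\sum_gf_g^2\leq1$. The coefficients of $\Phi(v_s)$ are non-negative, and the coefficient of $s$ exceeds $1-\epsilon$. Lemma \ref{coeff} gives $\|\Phi(v_s)-s\|<2\epsilon$.
\end{proof}

\section{Maximal Roe algebras}\label{roesec}

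In this section we prove parts (1) and (2) of Theorem \ref{main}. Throughout, $X$ is a metric space of \emph{bounded geometry}, meaning that $\sup_x|B(x;r)|$ is finite for each $r$.

\begin{definition}
Let $\C_u[X]$ be the $*$-algebra of matrices $T=(T_{xy})_{x,y\in X}$ with uniformly bounded entries that have finite propagation: for some $r$, we have $T_{xy}=0$ whenever $d(x,y)>r$. The \emph{maximal uniform Roe algebra} $C^*_{u,max}(X)$ is its maximal $C^*$-completion (compare \cite{GWY}).
\end{definition}

The algebra $\C_u[X]$ is spanned by its unitaries. Indeed, the graph joining points at distance at most $r$ has bounded degree, so is a finite union of matchings. Hence every element is a finite sum of products of an element of $\ell^\infty(X)$ with a permutation matrix of finite propagation.

Property A enters through the following result. It is Elek's theorem \cite{Elek} that uniform local amenability, in the sense of \cite{BNSWW}, implies property A. For the passage from graphs to metric spaces, see \cite[Lemma 3.4]{DT} or \cite[Section 2]{FLZ}.

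\begin{theorem}\label{elek}
Assume that $X$ does not have property A. Then there are $r_0,h>0$ with the following property. For every $K$ there is a finite non-empty set $W\subseteq X$ such that, in the graph on $W$ joining distinct points at distance at most $r_0$, every $E\subseteq W$ with $|E|\leq K$ sends at least $h|E|$ edges to $W\setminus E$.
\end{theorem}

We will also use a theorem of Pyber, R\"odl and Szemer\'edi \cite{PRS}: there is a constant $C$ such that any graph with $N\geq 1$ vertices, maximum degree at most $\Delta'\geq2$, and at least $CN\log\Delta'$ edges contains a $4$-regular subgraph.

The next proposition is a finite analogue of the Gaboriau--Lyons theorem; see \cite{Kun} for a related result about expanders. The proof uses Erd\H{o}s's deletion method.

\begin{proposition}\label{girth}
Assume that $X$ does not have property A. Then there is $r>0$ such that for every $n$ there are a finite non-empty set $Y_n\subseteq X$ and an action of $\F$ on $Y_n$ with the following properties.
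\begin{enumerate}
\item The generators $a$ and $b$ move each point by at most $r$.
\item No non-trivial element of length at most $n$ fixes a point.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $r_0$ and $h$ be as in Theorem \ref{elek}, and let $\Delta$ bound the size of balls of radius $r_0$. Then $h\leq\Delta$. Set $\lambda=1-h^2/(4\Delta^2)$, and fix $j$ so large that
\begin{equation}\label{choosej}
(\lambda^{-j}-2)/4\geq Cj\log(\Delta+1).
\end{equation}
We take $r=jr_0$. Given $n\geq2$, let $W$ be as in Theorem \ref{elek} for $K=(\Delta+1)^{jn}$. Let $\mathcal{L}$ be the graph Laplacian of $W$, and let $P=1-\mathcal{L}/(2\Delta)$. This is a symmetric stochastic matrix, and a positive operator.

Let $f$ be a function whose support has at most $K$ points. Summing over the edges $\{y,y'\}$ of $W$, the co-area formula and the Cauchy--Schwarz inequality give
$$
h\|f\|^2\leq\sum_{\{y,y'\}}\big||f(y)|^2-|f(y')|^2\big|\leq\langle f,\mathcal{L}f\rangle^{1/2}(2\Delta)^{1/2}\|f\|.
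$$
Hence the compression of $P$ to any set of at most $K$ points has norm at most $\lambda$. A path of length $t\leq jn$ from a given point stays in a ball with at most $K$ points. It follows that
\begin{equation}\label{decay}
P^t(y,y')\leq\lambda^t\qquad\text{for all }y,y'\in W\text{ and }t\leq jn.
\end{equation}

Form a random graph on $W$ by joining distinct points $y,y'$ independently, with probability $P^j(y,y')/(2\lambda^j)$. This number is at most $1/2$ by line \eqref{decay}. Every edge has length at most $r$, and every degree is at most $(\Delta+1)^j$. The expected number of edges is
$$
\frac{1}{4\lambda^j}\sum_{y\in W}(1-P^j(y,y))\geq\frac{\lambda^{-j}-1}{4}|W|.
$$
For $3\leq t\leq n$, the expected number of cycles of length $t$ is at most
$$
(2\lambda^j)^{-t}\sum_{y\in W}P^{jt}(y,y)\leq2^{-t}|W|.
$$
Delete one edge from each of these cycles. For some outcome we are left with a graph of girth greater than $n$ with at least $(\lambda^{-j}-2)|W|/4$ edges. By line \eqref{choosej} it has a $4$-regular subgraph. Let $Y_n$ be the vertex set of this subgraph.

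By Petersen's theorem, the subgraph is the union of two edge-disjoint $2$-factors. Orienting their cycles gives two permutations of $Y_n$, and so an action of $\F$ satisfying (1). Reduced words trace out non-backtracking paths, so (2) follows from the bound on the girth.
\end{proof}

We now average matrix coefficients over the sets $Y_n$. Points that are close in $X$ may be joined in $Y_n$ by very long words, so the averages at a finite stage need not be positive. The main point of the next proof is that this defect vanishes in the limit.

\begin{proposition}\label{roedom}
If $X$ does not have property A, then $C^*_{u,max}(X)$ dominates $\F$.
\end{proposition}

\begin{proof}
Let $(Y_n)$ be as in Proposition \ref{girth}. As $|Y_n|\to\infty$, we may pass to a subsequence and assume that
\begin{equation}\label{sparse}
|Y_1|+\dots+|Y_{n-1}|\leq|Y_n|/n.
\end{equation}
Fix a non-principal ultrafilter $\omega$ on $\N$. For $T\in\C_u[X]$ and $w\in\F$, define
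$$
\phi_{n,w}(T)=\frac1{|Y_n|}\sum_{y\in Y_n}T_{wy,y},\qquad
\Phi(T)=\sum_{w\in\F}\Big(\lim_{n\to\omega}\phi_{n,w}(T)\Big)w.
$$
For any finite set of words $w$, the points $wy$ are distinct once $n$ is large. So the coefficients of $\Phi(T)$ have $\ell^1$-norm at most $\sup_y\sum_x|T_{xy}|$, and $\Phi$ is a well-defined linear map into $C^*(\F)$. For the same reason, $\Phi(1)=1$.

We check the hypothesis of Lemma \ref{extend}. Let $T_1,\dots,T_m$ have propagation at most $R$. After rescaling, assume that their entries have modulus at most one. Let $N$ bound the size of balls of radius $2R$. For $z,y\in X$, write
$$
c_{z,y}=\big((T_1)_{zy},\dots,(T_m)_{zy}\big),
$$
which is zero unless $d(z,y)\leq R$. For $y,y'\in Y_n$, let $\ell_n(y',y)\in\N\cup\{0,\infty\}$ be the least length of a word taking $y$ to $y'$.

Fix $L\geq1$ and $n\geq3L$. If $\ell_n(y',y)\leq L$, then there is a unique $\sigma(y',y)\in\F$ of length at most $L$ taking $y$ to $y'$. Setting $E_z=Y_n\cap B(z;R)$, we have
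\begin{equation}\label{truncate}
\sum_{|w|\leq L}[\phi_{n,w}(T_i^*T_j)]_{i,j}\otimes w=\frac1{|Y_n|}\sum_{z\in X}P_z,
\end{equation}
where
$$
P_z=\sum_{\substack{y,y'\in E_z\\ \ell_n(y',y)\leq L}}c_{z,y'}^*c_{z,y}\otimes\sigma(y',y).
$$
Each $P_z$ is self-adjoint, and has norm at most $mN^2$.

Call $z$ \emph{bad} if $E_z$ contains points $y,y'$ with $L<\ell_n(y',y)\leq2L$. If $z$ is not bad, then `$\ell_n\leq L$' is an equivalence relation on $E_z$. Moreover $\sigma$ is a cocycle on it, as no non-trivial word of length at most $3L$ has a fixed point. Hence $P_z\geq0$ by Lemma \ref{square}.

To count the bad points, let
$$
\beta_n(L)=\frac{1}{|Y_n|}\big|\{(y',y)\in Y_n\times Y_n: d(y',y)\leq2R,\ L<\ell_n(y',y)\leq2L\}\big|.
$$
Each pair lies in at most $N$ of the sets $E_z$, so there are at most $N\beta_n(L)|Y_n|$ bad points. The element in line \eqref{truncate} is therefore bounded below by $-mN^3\beta_n(L)$.

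The intervals $(2^k,2^{k+1}]$ are disjoint, so $\sum_k\beta_n(2^k)\leq N$ for every $n$. The numbers $\beta(2^k)=\lim_{n\to\omega}\beta_n(2^k)$ are thus summable, and in particular tend to zero. Take $L=2^k$ in line \eqref{truncate}, let $n\to\omega$, and then let $k\to\infty$. This gives $[\Phi(T_i^*T_j)]_{i,j}\geq0$. By Lemma \ref{extend}, $\Phi$ extends to a ucp map on $C^*_{u,max}(X)$.

It remains to find the contractions. The sets $Y_n'=Y_n\setminus(Y_1\cup\dots\cup Y_{n-1})$ are disjoint. For $s\in\{a,b\}$, let $v_s$ be the matrix with $(v_s)_{sy,y}=1$ whenever $y$ and $sy$ both lie in $Y_n'$ (using the action on $Y_n$), and with all other entries zero. This is a partial isometry in $\C_u[X]$. Line \eqref{sparse} gives $\phi_{n,s}(v_s)\geq1-2/n$. Hence $\Phi(v_s)=s$ by Lemma \ref{coeff}.
\end{proof}

\begin{theorem}\label{roethm}
The following are equivalent.
\begin{enumerate}
\item $X$ has property A.
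\item $C^*_{u,max}(X)$ has the WEP.
\item $C^*_{u,max}(X)$ is QWEP.
\end{enumerate}
If $Y$ is another bounded geometry metric space, then $C^*_{u,max}(X)\odot C^*_{u,max}(Y)$ has a unique $C^*$-norm if and only if $X$ or $Y$ has property A.
\end{theorem}

\begin{proof}
If $X$ has property A, then $C^*_{u,max}(X)=C^*_u(X)$ (see \cite{SW}), and this algebra is nuclear (see \cite[Theorem 5.5.7]{BO}). This shows that (1) implies (2), and gives the `if' part of the last statement. Clearly (2) implies (3). The remaining implications follow from Propositions \ref{roedom} and \ref{obstruct}.
\end{proof}

\section{Amenable actions}\label{actsec}

In this section we prove part (3) of Theorem \ref{main}. We let a countable group $G$ act on $\T^G$ and $[0,1]^G$ by $(gt)_h=t_{g^{-1}h}$.

We need the following extension of the Gaboriau--Lyons theorem, due to Bowen, Hoff and Ioana \cite[Theorem A]{BHI}. Let $\mathcal{R}$ be an ergodic, non-amenable, probability measure preserving countable equivalence relation. Consider its Bernoulli extension, obtained by labelling the points of each class with independent uniform elements of $[0,1]$. Then this extension contains the orbits of an essentially free action of $\F$.

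\begin{theorem}\label{actthm}
Let $G$ be a countable group acting on a compact metrizable space $\Omega$. If the action is amenable, then $C(\Omega\times\T^G)\rtimes G$ is nuclear. If it is not, then this algebra dominates $\F$, and so is not QWEP.
\end{theorem}

\begin{proof}
Amenability passes to extensions, which gives the first statement. Assume that the action is not amenable, so that in particular $G$ is infinite. We use standard facts on measured amenability from \cite{ADR}. There is a quasi-invariant probability measure on $\Omega$ for which the action is not amenable in Zimmer's sense. Let $\Omega_1$ be the product of its Maharam extension $\Omega\times\R$ with the Bernoulli shift $[0,1]^G$. The action on $\Omega_1$ is essentially free and preserves a $\sigma$-finite measure. It is still non-amenable, because $\R$ is amenable and the Bernoulli shift preserves a probability measure. Passing to an ergodic component, we may assume in addition that it is ergodic.

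Let $I_1\subseteq\Omega_1$ have finite positive measure, and let $\mathcal{R}$ be the restriction of the orbit relation to $I_1$. This is ergodic and non-amenable. Set
$$
\Omega_2=\Omega_1\times[0,1]^G,\qquad I_2=I_1\times[0,1]^G.
$$
A point $(x,t)\in I_2$ labels the $\mathcal{R}$-class of $x$, by giving $h^{-1}x$ the label $t_h$. This defines a measure preserving map from $I_2$ to the Bernoulli extension of $\mathcal{R}$ which is bijective on classes. So the action of $\F$ given by \cite{BHI} lifts to an essentially free action on $I_2$, with orbits contained in $G$-orbits.

Let $p:\Omega_2\to\Omega$ be the projection, and let $\varphi:\Omega_2\to\T$ be any Borel injection. Then
$$
\Omega_2\to\Omega\times\T^G,\qquad x\mapsto\big(p(x),(\varphi(h^{-1}x))_{h\in G}\big)
$$
is an equivariant Borel injection. Use it to transport the measure, the set $I_2$ and the action of $\F$ to $\Omega\times\T^G$. Now apply Corollary \ref{subrel} and Proposition \ref{obstruct}.
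\end{proof}

\section{Groups without free subgroups}\label{gpsec}

In this section we prove parts (4) and (5) of Theorem \ref{main}. We start with wreath products $L\wr G=(\bigoplus_GL)\rtimes G$. Here we use Bowen's sharpening \cite{Bowen} of the Gaboriau--Lyons theorem: if $G$ is countable and non-amenable, then the orbit relation of every Bernoulli shift of $G$ with non-trivial base contains the orbits of an essentially free action of $\F$.

\begin{theorem}\label{wreath}
Let $L$ and $G$ be countable groups, with $L$ non-trivial and $G$ non-amenable. Then $C^*(L\wr G)$ dominates $\F$. In particular, if $L$ is non-trivial and amenable and $G$ is any countable group, then $C^*(L\wr G)$ is QWEP if and only if $G$ is amenable.
\end{theorem}

\begin{proof}
By Lemma \ref{perm} we may assume that $L$ is cyclic. Then $C^*(L\wr G)=C(\widehat{L}^G)\rtimes G$. With Haar measure, $\widehat{L}^G$ is a Bernoulli shift with non-trivial base, so Corollary \ref{subrel} applies. The last statement follows from Proposition \ref{obstruct}, as $L\wr G$ is amenable when $L$ and $G$ are.
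\end{proof}

We recall two more families. A finitely generated residually finite group $G$ has \emph{positive rank gradient} if it has a decreasing sequence $(G_n)$ of finite index normal subgroups with trivial intersection such that
$$
\lim_n\frac{d(G_n)-1}{[G:G_n]}>0.
$$
Here $d$ denotes the least number of generators. Osin \cite{Osin} and Schlage-Puchta \cite{SP} constructed torsion groups of this kind.

For a subring $A$ of $\R$, Monod's group $H(A)$ consists of the homeomorphisms of $\R\cup\{\infty\}$ that fix $\infty$ and are piecewise in $PSL_2(A)$, with finitely many breakpoints, each of which is fixed by a hyperbolic element of $PSL_2(A)$. If $A\neq\Z$, then $H(A)$ is non-amenable and has no non-abelian free subgroup \cite{Monod}.

\begin{theorem}\label{groups}
The algebra $C^*(G)$ dominates $\F$, and so is not QWEP, in each of the following cases.
\begin{enumerate}
\item $G$ is the free Burnside group $B(m,kn)$, where $m\geq3$, $k\geq2$, and $n\geq665$ is odd.
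\item $G$ is finitely generated and residually finite, with positive rank gradient.
\item $G=H(A)$ for a subring $A\neq\Z$ of $\R$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), we use an observation of Monod and Ozawa \cite{MO}. The group $(\Z/k)\wr B(2,n)$ has three generators and exponent dividing $kn$, so it is a quotient of $G$. As $B(2,n)$ is non-amenable \cite{Adian}, Theorem \ref{wreath} and Lemma \ref{perm} apply.

For (2), let $\Omega$ be the inverse limit of the groups $G/G_n$, with Haar measure. The action of $G$ on $\Omega$ is free and ergodic, and its cost is one plus the rank gradient \cite{AN}. An ergodic equivalence relation of cost greater than one contains the orbits of an essentially free action of $\F$; this combines results of Kechris and Miller, Pichot and Hjorth (see \cite{GL,Hou}). Given $\epsilon>0$, Corollary \ref{subrel} thus provides a ucp map $\Phi:C(\Omega)\rtimes G\to C^*(\F)$ and contractions $v_s$ with $\|\Phi(v_s)-s\|<\epsilon$.

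The images of the algebras $C(G/G_n)\rtimes G$ in $C(\Omega)\rtimes G$ increase and have dense union. So for some $n$, we may take $v_a$ and $v_b$ to be images of contractions in
$$
C(G/G_n)\rtimes G\cong M_k(C^*(G_n)),\qquad k=[G:G_n].
$$
Pull $\Phi$ back to this algebra, and compose with the conditional expectation $M_k(C^*(G))\to M_k(C^*(G_n))$. This gives the map required by Definition \ref{domdef}.

For (3), we adapt the argument of Carri\`ere and Ghys \cite{CG} that underlies Monod's proof of non-amenability. By Lemma \ref{perm} we may assume that $A$ is countable. As $A$ is dense in $\R$, the group $PSL_2(A)$ is dense in $PSL_2(\R)$, and so contains a dense free subgroup \cite{BG}. Any neighbourhood of the identity therefore contains two non-commuting elements $g_a,g_b$ of this subgroup, and these freely generate a copy of $\F$. Let $I=[0,1]$. Given $\epsilon>0$, choose $g_a$ and $g_b$ so close to the identity that they have no pole in $I$ and
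\begin{equation}\label{near}
\int_{I\cap g_s^{-1}I}g_s'(y)^{1/2}\,dy>1-\epsilon,\qquad s\in\{a,b\}.
\end{equation}

We claim that $g=g_s$ agrees on $I$ with an element $h_s$ of $H(A)$. This is clear if $g$ fixes $\infty$. Otherwise, let $J$ be the component of $\R\setminus\{g^{-1}(\infty)\}$ containing $I$. The function $g(y)-y$ tends to $+\infty$ at both ends of $J$, or to $-\infty$ at both ends. So for a suitable integer $q$ there are points $\xi_-<0$ and $\xi_+>1$ in $J$ with $g(\xi_\pm)=\xi_\pm+q$. These are fixed points of the element $y\mapsto g(y)-q$ of $PSL_2(A)$, which is therefore hyperbolic. Let $h_s$ equal $g$ on $[\xi_-,\xi_+]$, and equal $y\mapsto y+q$ elsewhere. This proves the claim.

Remove from $I$ the countable set of points with non-trivial stabiliser in $\F=\langle g_a,g_b\rangle$. Let $S$ consist of the pairs of remaining points that lie in the same $\F$-orbit and in the same $H(A)$-orbit, and let $\sigma(wy,y)=w$. Apply Proposition \ref{cpmap} to the action of $H(A)$ on $\R\cup\{\infty\}$ with Lebesgue measure. Composing with the natural map from $C^*(H(A))$ to the crossed product gives a ucp map $\Phi:C^*(H(A))\to C^*(\F)$. The coefficients of $\Phi(h_s)$ are non-negative, and by line \eqref{near} the coefficient of $s$ exceeds $1-\epsilon$. Lemma \ref{coeff} gives $\|\Phi(h_s)-s\|<2\epsilon$.
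\end{proof}

\begin{corollary}
Let $G$ and $H$ each be either a wreath product $L\wr\Gamma$ of countable groups with $L$ non-trivial and $\Gamma$ non-amenable, or a group from Theorem \ref{groups}. Then $C^*(G\times H)$ is not residually finite dimensional.
\end{corollary}

\begin{proof}
We have $C^*(G\times H)=C^*(G)\otimes_{max}C^*(H)$. Every finite dimensional representation of this algebra factors through the minimal tensor product, which is a proper quotient by Proposition \ref{obstruct}.
\end{proof}

\section{Questions and comments}\label{qsec}

We end with the problems that our method leaves open.

\begin{questions}
\begin{enumerate}
\item Does the WEP for $C^*(G)$ imply that $G$ is amenable? The theorem of Gaboriau and Lyons gives a free subrelation for every non-amenable group. However, its generators are only piecewise in $G$, and we need the pieces to be visible in the algebra. In Section \ref{gpsec} they are supplied by the lamps or by the finite quotients, or else a single piece has almost full measure. We see no substitute for a general group.
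\item Can the factor $\T^G$ be removed from Theorem \ref{actthm} when the action on $\Omega$ is free?
\item Does Theorem \ref{groups} extend to free Burnside groups of large prime exponent? These have no quotients of the kind used in its proof.
\end{enumerate}
\end{questions}

\end{document}
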